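\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathbb{X}}
\newcommand{\e}{\epsilon}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\osc}{osc}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{RHproblem}[theorem]{RH problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[The ``good'' Boussinesq equation]{The ``good'' Boussinesq equation:\\ the zero-dispersion limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

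\begin{abstract}
We prove that solutions of the ``good'' Boussinesq equation converge weakly, at all times, as the dispersion tends to zero. The initial data may be periodic, localized, or step-like, and of any shape, provided that the ranges of their two Riemann invariants are separated. The limit is obtained by minimizing an explicit convex functional. More generally, for rapidly oscillating data of bounded energy in the range of the Miura map, we express the limit through the solution of a nonlinear Riemann-Hilbert problem and show that it obeys the kinetic equation of soliton gas theory.
\end{abstract}

\maketitle

\noindent
{\small{\sc AMS Subject Classification (2020)}: 35B25, 35Q15, 35Q53, 37K15.}

\noindent
{\small{\sc Keywords}: Boussinesq equation, zero-dispersion limit, Lax-Levermore theory, Riemann-Hilbert problem, soliton gas.}

\section{Introduction}
The equations named after Boussinesq \cite{B1872} are among the oldest models in which nonlinear steepening competes with dispersion. Their linearly well-posed version, the ``good'' Boussinesq equation, reads
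\begin{align}\label{good}
 \tilde u_{tt} - \tilde u_{xx} + (\tilde u^2)_{xx} + \e^2 \tilde u_{xxxx} = 0,
\end{align}
where $\e>0$ measures the strength of the dispersion. After the substitution $\tilde u(x,t) = \frac12 + \frac{4}{\sqrt3}u(3^{-1/4}x,t)$, it can be written as the system
\begin{align}\label{system}
 u_t = v_x, \qquad v_t + \tfrac43 (u^2)_x + \tfrac{\e^2}{3}u_{xxx} = 0.
\end{align}
Zakharov \cite{Z1974} found that \eqref{system} has the Lax form $\e\mathsf{L}_t + [\mathsf{L},\mathsf{A}] = 0$ with
\begin{align}\label{LA}
 \mathsf{L} = \e^3\partial_x^3 + 2\e u\partial_x + \e u_x + v, \qquad \mathsf{A} = \e^2\partial_x^2 + \tfrac43 u.
\end{align}

The periodic problem for \eqref{system} was studied by McKean \cite{M1981}. On the line, Charlier and Lenells \cite{CL2022} represented generic solitonless Schwartz class solutions by means of a $3\times3$ Riemann-Hilbert (RH) problem, and this led to the long-time asymptotic formulas of \cite{CLW2023, WZ2025}. Small solutions of \eqref{good} are global down to the regularity $H^{-1/2}$ \cite{CS2026, H2026}, and small long waves are governed by two KdV equations \cite{H2026}. Large solutions can blow up \cite{KL1978, S1990}.

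These works do not describe how a wave of amplitude one and length $\e^{-1}$ evolves over times of order $\e^{-1}$ when the dispersion is of order one. After rescaling, this is the problem of finding the limit of \eqref{system} as $\e\to0$. For $\e=0$ and $u<0$, the system is hyperbolic with Riemann invariants
\begin{align}\label{riemann}
 \lambda_\pm = v \pm 2(-2u/3)^{3/2}.
\end{align}
Its solutions typically break in finite time. The dispersive solutions are then expected to oscillate on the scale $\e$, so that only a weak limit can exist.

For the KdV equation, such a limit was found by Lax and Levermore \cite{LL1983}. Their theory was developed further in \cite{V1987, DVZ1997} and carried over to the defocusing nonlinear Schr\"odinger equation in \cite{JLM1999}. These papers concern profiles of special shapes, whose spectral data are replaced by WKB approximations. For the Benjamin-Ono equation, an explicit solution formula allowed G\'erard to treat general data \cite{G2024}. For rapidly oscillating data, the limit is predicted to obey a kinetic equation \cite{E2003}, which has recently been derived for the Toda lattice by Aggarwal and Nicoletti \cite{AN2026}. Much less is known when the Lax pair is of size three. Semiclassical soliton ensembles for the three-wave system were studied in \cite{BJM2017}. For the Boussinesq equation, formal modulation equations follow from \cite{K1988}, and Bonnemain and Doyon \cite{BD2024} obtained a kinetic equation by heuristic arguments. We know of no earlier proof that the limit of \eqref{system} exists after the breaking time.

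In this paper, we prove that the limit exists at all times and determine it. There are four main results:
\begin{enumerate}[$-$]
\item Theorem \ref{directth} gives global solutions, with bounds uniform in $\e$, for a class of data that we call admissible. This class contains all fixed smooth periodic or step-like data with $\sup\lambda_- < 0 < \inf\lambda_+$, as well as data that oscillate on the scale $\e$.

\item Theorem \ref{RHth} shows that, once a spectral function of the initial data converges, the solutions converge weakly at every time. The limit $(\bar u,\bar v)$ is recovered from the unique solution of a nonlinear RH problem.

\item Theorem \ref{kineticth} shows that the limiting density of states obeys the kinetic equation.

\item Theorem \ref{LLth} shows that, for data that do not oscillate,
\begin{align}\label{LLformula}
 \bar u = \tfrac32 F_{xx}, \qquad \bar v = \tfrac32 F_{xt},
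\end{align}
where $F(x,t)$ is the minimum of the explicit convex functional \eqref{Jdef}.
\end{enumerate}
The data are not modified, and no analyticity, monotonicity, or genericity is assumed. For instance, \eqref{LLformula} gives the limit of \eqref{good} for every smooth periodic profile released from rest with $\max\tilde u<1/2$, which is the whole range of strict hyperbolicity. It also gives the weak long-time limit for step-like data when $\e=1$. We do not describe the phases of the oscillations, and we do not treat data whose Riemann invariants overlap.

The first difficulty is that $\mathsf{L}$ is neither self-adjoint nor skew-adjoint. We replace self-adjointness by positivity. The factorization of $\mathsf{L}$ into first-order factors \cite{FG1981, CL2024} turns the spectral problem into a cyclic system, and we show that this system preserves a cone in $\C^3$ whenever the spectral parameter $\lambda$ is not real. Its solution space then splits into three lines, the angles between which are bounded below by a power of $\e$. The same factorization makes the indefinite energy of \eqref{system} coercive.

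The second difficulty is to identify the limit without a formula for the solution. The transfer matrix between two points of space-time is entire in $\lambda$, so its exponential growth rate is subharmonic. We show that this fact, applied to a point $(x,t)$ and to all points $(y,0)$ of the initial line, determines the limit at $(x,t)$. Several older ideas enter here. Our function $g$ is a nonstationary version of the Floquet exponent of Johnson and Moser \cite{JM1982} and plays the role of the $g$-function of \cite{DVZ1997}. Subharmonicity of Lyapunov exponents was exploited by Craig and Simon \cite{CS1983}. Comparison with a one-parameter family of reference states is in the spirit of Kruzhkov \cite{K1970}. Finally, our jump condition is a weak form of the relation between height fields with which H\"ubner and Doyon \cite{HD2024} solve kinetic equations.

\subsection{Outline of the paper}
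Section \ref{mainsec} contains the statements. In Section \ref{specsec}, we prove the energy estimates, analyze the spectral problem, and prove Theorem \ref{directth}. The function $g$ is constructed in Section \ref{gsec}. Theorems \ref{RHth} and \ref{kineticth} are proved in Section \ref{RHsec}, and Theorem \ref{LLth} in Section \ref{LLsec}. Uniqueness for the RH problem is established in the appendix.

\section{Main results}\label{mainsec}
The variable $x$ ranges over $\X$, which is either $\R$ or a circle of fixed length. Functions on the circle are viewed as periodic functions on $\R$. The parameter $\e$ ranges over a subset of $(0,1]$ that accumulates at $0$. We write $H^\infty = \bigcap_n H^n$, $\omega = e^{2\pi i/3}$, and
$$\Omega_1 = \C\setminus(-\infty,0], \qquad \Omega_3 = \C\setminus[0,\infty), \qquad \C_+ = \{\im\lambda>0\}.$$
A locally integrable function is called subharmonic if its Laplacian is nonnegative as a distribution.

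\subsection{The direct problem}
For a complex-valued function $q = \xi+i\eta$, the Miura map $\mathcal{M}_\e(q) = (u,v)$ is defined by
\begin{align}\label{miura}
 u = -\tfrac32|q|^2 - \sqrt3\,\e\eta_x, \qquad
 v = -2\re q^3 + \sqrt3\,\e(\xi\eta_x+3\eta\xi_x) + \e^2\xi_{xx}.
\end{align}
Let $q_*$ be a fixed smooth function which is constant near $+\infty$ and near $-\infty$; the two constants may differ. On the circle we take $q_*=0$.

\begin{definition}\label{admissibledef}
A family of data $(u_0^\e,v_0^\e) = \mathcal{M}_\e(q_0^\e)$ is {\it admissible} if $r^\e := q_0^\e-q_*$ belongs to $H^\infty(\X)$ and
$$\sup_\e\big(\|r^\e\|_{L^2} + \|r^\e\|_{L^6} + \|\e^2 r^\e_{xx}\|_{L^2}\big)<\infty.$$
It is {\it slowly varying} if, in addition, the functions $q_0^\e$ are uniformly bounded and converge a.e.\ to a function $q_0$. We then call $(u_0,v_0) = (-\frac32|q_0|^2,-2\re q_0^3)$ its {\it profile}.
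\end{definition}

Given a profile and $\lambda\notin\R$, let $p = (p_1,p_2,p_3)(y,\lambda)$ consist of the roots of
\begin{align}\label{cubic}
 p_j^3 + 2u_0(y)p_j + v_0(y) = \lambda, \qquad \re p_1>\re p_2>\re p_3.
\end{align}
We check in Section \ref{directsubsec} that the inequalities are strict and that $p_j$ extends analytically to $\Omega_j$ for $j=1,3$. On the real line, we use the boundary values from $\C_+$.

\subsubsection{Assumption of separated Riemann invariants}
For data that do not depend on $\e$, admissibility will follow from an elementary condition.

\begin{assumption}[Separated Riemann invariants]\label{sepassumption}
The functions $u_0<0$ and $v_0$ are smooth and real. Either both are periodic on $\X$, or both have derivatives in the Schwartz class $\mathcal{S}(\R)$. Their Riemann invariants \eqref{riemann} satisfy
$$\sup_x\lambda_-(x) < 0 < \inf_x\lambda_+(x).$$
\end{assumption}

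Adding a constant to $v$ preserves \eqref{system}, so only the inequality $\sup\lambda_-<\inf\lambda_+$ matters. It says that the smallest rectangle in the $(\lambda_-,\lambda_+)$-plane containing the data lies in the region of strict hyperbolicity.

\subsubsection{Assumption of convergent spectral data}
A nonzero solution $\Psi$ of a linear first-order system is {\it minimal} at $-\infty$ (or at $+\infty$) if $|\Psi|/|Y|\to0$ there for every solution $Y$ that is not a multiple of $\Psi$. For a third-order equation, this refers to the vector $(\psi,\psi_x,\psi_{xx})$. Let $\mathsf{L}$ be built from admissible data. By Proposition \ref{Psiprop}, the equation $\mathsf{L}\psi=\lambda\psi$ has a unique solution $\psi^\e(y,\lambda)$ with $\psi^\e(0,\lambda)=1$ which is minimal at $-\infty$ if $\lambda>0$ and at $+\infty$ if $\lambda<0$. This solution is positive.

\begin{assumption}[Convergent spectral data]\label{convassumption}
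For every $y\in\R$ and $\lambda\in\R\setminus\{0\}$, the quantity $\e\log\psi^\e(y,\lambda)$ has a limit as $\e\to0$.
\end{assumption}

We denote the limit by $g_1^0(y,\lambda)$ for $\lambda>0$ and by $g_3^0(y,\lambda)$ for $\lambda<0$. Proposition \ref{gprop} shows that every admissible family satisfies Assumption \ref{convassumption} along a subsequence, and that $g_j^0(y,\cdot)$ extends analytically to $\Omega_j$. We put $g_2^0=-g_1^0-g_3^0$.

\subsubsection{Statement of the first theorem}

\begin{theorem}[Global solutions and their spectral data]\label{directth}\leavevmode
\begin{enumerate}[$(i)$]
\item For admissible data, \eqref{system} has a unique global smooth solution $(u^\e,v^\e)$ with $u^\e-u_0^\e,\ v^\e-v_0^\e\in C(\R;H^\infty(\X))$. For each $\tau>0$, it is bounded in $L^3_{loc}(\R)\times L^2_{loc}(\R)$ uniformly in $\e$ and $|t|\le\tau$.

\item A slowly varying family satisfies Assumption \ref{convassumption}, and
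\begin{align}\label{g0p}
 g^0(y,\lambda) = \int_0^y p(y',\lambda)\,dy'.
\end{align}

\item Suppose that $(u_0,v_0)$ satisfies Assumption \ref{sepassumption}, or that $0\ge u_0\in\mathcal{S}(\R)$ and $v_0=0$. Then the constant family $(u_0^\e,v_0^\e)=(u_0,v_0)$, restricted to small $\e$, is slowly varying with profile $(u_0,v_0)$.
\end{enumerate}
\end{theorem}
\begin{proof}
See Section \ref{directsubsec}.
\end{proof}

\subsection{The inverse problem}
We now recover the limit of $(u^\e,v^\e)$ from $g^0$.

\subsubsection{The RH problem for $g$}
With a triple $g=(g_1,g_2,g_3)$ we associate
$$h_1 = \re(g_2-g_3), \qquad h_3 = \re(g_1-g_2).$$
The functions $h_1^0$ and $h_3^0$ are formed from $g^0$ in the same way.

\begin{RHproblem}[RH problem for $g$]\label{RHg}
Given $(x,t)\in\R^2$, find a triple $g(x,t,\cdot)$ with the following properties:
\begin{enumerate}[(a)]
\item For $j=1,3$, the function $g_j$ is analytic in $\Omega_j$ and real on $\Omega_j\cap\R$. Moreover, $g_1+g_2+g_3=0$ in $\C\setminus\R$.

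\item For $j=1,3$ and every $y\in\R$, the function $|h_j(x,t,\cdot)-h_j^0(y,\cdot)|$ is subharmonic in $\Omega_j$.

\item The function $(1+|\lambda|)^{-2/3}\re g$ is bounded on $\C\setminus\R$, and
$$g_j(x,t,k^3) = kx+k^2t+O(k^{-1})$$
as $k\to+\infty$ if $j=1$ and as $k\to-\infty$ if $j=3$.
\end{enumerate}
\end{RHproblem}

\begin{remark}
Property (b) is a nonlinear jump condition on the half-line $\Omega_j\cap\R$. If the boundary values are regular, it says that $(h-h^0(y))(n-n^0(y))\ge0$ for all $y$, where $n$ is the jump in the normal derivative of $h$. For each real $\lambda$, the initial data trace out a monotone curve $y\mapsto(h^0,n^0)$, and the inequality confines $(h,n)$ to this curve. The formulation (b) requires no regularity of the boundary values.
\end{remark}

\subsubsection{Statement of the second and third theorems}

\begin{theorem}[The limit of \eqref{system} via the RH problem]\label{RHth}
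Consider an admissible family for which Assumption \ref{convassumption} holds. Then RH problem \ref{RHg} has a unique solution for each $(x,t)\in\R^2$. For each $t\in\R$, the solution $(u^\e,v^\e)(\cdot,t)$ converges weakly in $L^2_{loc}(\R)$ as $\e\to0$. The limit $(\bar u,\bar v)$ is weakly continuous in $t$, and as a distribution on $\R^2$ it is given by
\begin{align}\label{recover}
 \bar u = -\frac32\frac{\partial g^{(1)}}{\partial x}, \quad \bar v = -\frac32\frac{\partial g^{(1)}}{\partial t}, \quad
 g^{(1)} := \lim_{k\to+\infty}k\big(g_1(x,t,k^3)-kx-k^2t\big).
\end{align}
\end{theorem}

\begin{theorem}[Kinetic equation]\label{kineticth}
In the setting of Theorem \ref{RHth}, let $j\in\{1,3\}$. For a.e.\ $(x,t)$, the derivatives $\gamma=\partial_xh_j$ and $\beta=\partial_th_j$ exist for all $\lambda\notin\R$, and they extend to every point of $\Omega_j\cap\R$ as limits of averages over disks. The density of states $\rho=\frac1{4\pi}\Delta_\lambda\gamma\ge0$ and its current $\iota=-\frac1{4\pi}\Delta_\lambda\beta$ are Radon measures on $\Omega_j\cap\R$, and
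\begin{align}\label{kinetic}
 \rho_t+\iota_x=0, \qquad \gamma\,\iota+\beta\,\rho=0, \qquad \beta=0 \ \text{ on } \{\gamma=0\}.
\end{align}
The first equation holds in the sense of distributions, and the other two hold for a.e.\ $(x,t)$.
\end{theorem}
\begin{proof}[Proof of Theorems \ref{RHth} and \ref{kineticth}]
See Section \ref{RHsec}.
\end{proof}

The two half-lines carry the two families of waves. The functions $\gamma$ and $\beta$ are logarithmic potentials of $\rho$ and $-\iota$, in which the same family has weight $2$ and the other family has weight $-1$. The second equation in \eqref{kinetic} is therefore a linear integral equation for the effective velocity $\iota/\rho$, of the type proposed in \cite{E2003, BD2024}.

\subsection{The variational formula}
Let $(u_0,v_0)$ be the profile of a slowly varying family. For $W:\C_+\to\R^3$, define a function on $\R$ in terms of the boundary values of $W$ by
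$$[W](\lambda) = \begin{cases} W_1(\lambda)-W_2(\lambda), & \lambda<0,\\ W_2(\lambda)-W_3(\lambda), & \lambda>0.\end{cases}$$
Let $\mathcal{V}$ be the space of all $W$ such that $W_1+W_2+W_3=0$, $\nabla W\in L^2(\C_+)$, and $[W]$ has compact support. For real $\lambda$, put
\begin{align}\nonumber
 &H(y,\lambda) = \int_0^y[\re p(y',\cdot)](\lambda)\,dy', \qquad
 \rho_0(y,\lambda) = \frac1\pi\bigg|\im\frac{1}{3p_2(y,\lambda)^2+2u_0(y)}\bigg|,\\ \label{Ndef}
 &N(s,\lambda) = \sup_{y\in\R}\int_0^y\big(s-H(y',\lambda)\big)\rho_0(y',\lambda)\,dy' \in[0,\infty].
\end{align}
The function $N$ is convex in $s\in\R$. We consider the functional
\begin{align}\label{Jdef}
 J_{x,t}(W) = \frac1{2\pi}\int_{\C_+}|\nabla W|^2 + \int_\R N\big([W](\lambda),\lambda\big)d\lambda - \ell_{x,t}(W),
\end{align}
where
$$\ell_{x,t}(W) = \frac{\sqrt3}{2\pi}\int_\R(x-2kt)\,[W](k^3)\,dk.$$

\begin{theorem}[Zero-dispersion limit of \eqref{system}]\label{LLth}
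Let $(u^\e,v^\e)$ be the solution of \eqref{system} with fixed data $(u_0,v_0)$ satisfying Assumption \ref{sepassumption}, or more generally with slowly varying data of profile $(u_0,v_0)$. Then $J_{x,t}$ has a unique minimizer in $\mathcal{V}$, and $F(x,t):=\min_{\mathcal{V}}J_{x,t}$ is a concave $C^1$ function on $\R^2$. For each $t\in\R$, the solution converges weakly in $L^2_{loc}(\R)$ as $\e\to0$, and the limit is given by \eqref{LLformula} in the sense of distributions on $\R^2$.
\end{theorem}
\begin{proof}
See Section \ref{LLsec}.
\end{proof}

\subsection{Corollaries}
We first return to equation \eqref{good}.

\begin{corollary}[Zero-dispersion limit of \eqref{good}]
Let $\tilde u_0<\frac12$ and $\tilde v_0$ be smooth, and either periodic with a common period or with derivatives in $\mathcal{S}(\R)$. Suppose that
$$\sup_x\big(\tilde v_0-\tfrac13(1-2\tilde u_0)^{3/2}\big) < c < \inf_x\big(\tilde v_0+\tfrac13(1-2\tilde u_0)^{3/2}\big)$$
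for some $c\in\R$. For small $\e$, the solution of \eqref{good} with $(\tilde u,\tilde u_t)|_{t=0}=(\tilde u_0,\tilde v_{0x})$ is global. As $\e\to0$, it converges weakly at every time, with limit $\frac12+2\sqrt3\,F_{xx}(3^{-1/4}x,t)$, where $F$ is associated with
$$u_0(x)=\tfrac{\sqrt3}{4}\big(\tilde u_0(3^{1/4}x)-\tfrac12\big), \qquad v_0(x)=\tfrac{3^{1/4}}{4}\big(\tilde v_0(3^{1/4}x)-c\big).$$
\end{corollary}
\begin{proof}
The pair $(u_0,v_0)$ satisfies Assumption \ref{sepassumption}, so Theorem \ref{LLth} applies.
\end{proof}

The second corollary shows that a step evolves into a self-similar wave that depends only on the two end states.

\begin{corollary}[Long-time limit for step-like data]
Let $(u,v)$ solve \eqref{system} on the line with $\e=1$ and data $\mathcal{M}_1(q_0)$, where $q_0-q_*\in H^\infty(\R)$. Let $\lambda^L_\pm$ and $\lambda_\pm^R$ be the Riemann invariants of the data at $-\infty$ and $+\infty$. Let $F(x,t)$ be the minimum of $\frac1{2\pi}\int_{\C_+}|\nabla W|^2-\ell_{x,t}(W)$ over all $W\in\mathcal{V}$ such that
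$$[W]\ge0 \ \text{ outside } [\lambda_-^L,\lambda_+^L], \qquad [W]\le0 \ \text{ outside } [\lambda_-^R,\lambda_+^R].$$
Then $F$ is positively homogeneous of degree two, and as $t\to+\infty$ the functions $z\mapsto(u,v)(zt,t)$ converge weakly in $L^2_{loc}(\R)$ to $\frac32(F_{xx},F_{xt})(z,1)$.
\end{corollary}
\begin{proof}
The functions $(u,v)(x/\e,t/\e)$ solve \eqref{system} with data $\mathcal{M}_\e(q_0(\cdot/\e))$. This family is slowly varying, and its profile is a sharp step. For a constant state, $\rho_0$ vanishes on $(\lambda_-,\lambda_+)$, whereas $\rho_0>0$ and $[\re p]=0$ outside $[\lambda_-,\lambda_+]$. Hence $N([W],\lambda)$ equals $0$ where the stated constraints hold and $+\infty$ elsewhere. Now apply Theorem \ref{LLth} at time $1$.
\end{proof}

By Theorem \ref{directth}$(iii)$ and scaling, this corollary applies in particular to every sufficiently wide step that satisfies Assumption \ref{sepassumption}.

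\section{Spectral analysis}\label{specsec}
We drop the superscript $\e$ when no confusion can arise. The constants $c,C>0$ do not depend on $\e$, and $\|f\|_{n,ul}:=\sup_y\|f\|_{L^n(y,y+1)}$.

\subsection{Preliminaries}
We recall the modified Boussinesq equation and its Lax pair \cite{FG1981, CL2024} in a convenient normalization. Put $a_j=2\re(\omega^{j+1}q)$ for $j\in\mathbb{Z}$, and $a=(a_1,a_2,a_3)$. Then $a_{j+3}=a_j$, $a_1+a_2+a_3=0$, and $|a|^2=6|q|^2$. Expanding the product shows that \eqref{miura} is equivalent to
\begin{align}\label{factor}
 \mathsf{L} = (\e\partial_x-a_3)(\e\partial_x-a_2)(\e\partial_x-a_1).
\end{align}
We extend a column vector $\Psi=(\psi_1,\psi_2,\psi_3)^T$ to a sequence by $\psi_{j+3}=\lambda\psi_j$ and consider the equations
\begin{align}\label{xpart}
 \e\,\partial_x\psi_j &= a_j\psi_j+\psi_{j+1},\\ \label{tpart}
 \e\,\partial_t\psi_j &= b_j\psi_j-a_{j+2}\psi_{j+1}+\psi_{j+2},
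\end{align}
where $b_j=a_j^2-\frac13|a|^2+\frac\e3(a_{j+2}-a_{j+1})_x$. They are compatible if and only if $\partial_ta_j=\partial_xb_j$, that is,
\begin{align}\label{modified}
 q_t = (\bar q^2)_x-\frac{i\e}{\sqrt3}q_{xx}.
\end{align}
In terms of $\psi=\psi_1$, equations \eqref{xpart} and \eqref{tpart} become $\mathsf{L}\psi=\lambda\psi$ and $\e\psi_t=\mathsf{A}\psi$. Thus, if $q$ solves \eqref{modified}, the first-order operator $\e\mathsf{L}_t+[\mathsf{L},\mathsf{A}]$ annihilates three independent functions, and $\mathcal{M}_\e(q)$ solves \eqref{system}.

For points $P,P'$ of the $(x,t)$-plane, the transfer matrix $T(P,P')$ is defined by $\Psi(P)=T(P,P')\Psi(P')$ for all solutions of \eqref{xpart}--\eqref{tpart}. It is entire in $\lambda$, and $\det T=1$ because both systems are traceless. The equations are invariant under the reflection
\begin{align}\label{reflection}
 (x,t,\lambda,a_j,\psi_j)\mapsto(-x,t,-\lambda,-a_j,(-1)^j\psi_j).
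\end{align}

\subsection{Energy estimates}
Global existence for \eqref{modified} with $L^2$ data is due to Gr\"unrock \cite{G2000}. We need step-like data and bounds that are uniform in $\e$.

\begin{proposition}[Uniform bounds]\label{energyprop}
For admissible data, \eqref{modified} has a global solution with $q-q_*\in C(\R;H^\infty(\X))$. For $|t|\le\tau$,
\begin{align}\label{bounds}
 \|a\|_{6,ul}+\|\e a_x\|_{3,ul}+\|u\|_{3,ul}+\|v\|_{2,ul}+\e^{1/2}\|a\|_{L^\infty}\le C_\tau.
\end{align}
\end{proposition}
\begin{proof}
Let $r=q-q_*$. The real-linear map $w\mapsto\bar q\bar w$ is symmetric. Hence the equation for $r$ is a symmetric hyperbolic system plus a skew-adjoint operator with constant coefficients, which drops out of all $H^n$ estimates. The classical energy method \cite[Chapter 2]{M1984} gives a local solution $r\in H^\infty$, which continues as long as $r$ and $r_x$ stay bounded. It therefore suffices to prove a priori estimates. Integration by parts gives
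$$\frac12\frac{d}{dt}\|r\|_{L^2}^2=\re\int\Big(\bar q_{*x}\bar r^2+\bar r\big((\bar q_*^2)_x-\tfrac{i\e}{\sqrt3}q_{*xx}\big)\Big)dx,$$
so $\|r\|_{L^2}\le C_\tau$.

In the rest of this proof, a prime denotes $\e\partial_x$. The energy density $\frac12v^2+\frac16(u')^2-\frac49u^3$ of \eqref{system} has time derivative $\partial_x\big(\frac13u'v'-\frac13vu''-\frac43u^2v\big)$. Inserting \eqref{miura}, we find that this density agrees, up to the prime of a polynomial in $q,q'$ and their conjugates, with $E=E_2+E_1(q)\cdot q'+E_0(q)$, where
\begin{align*}
 &E_2=\tfrac12|q''|^2+\tfrac5{\sqrt3}\im(qq'q'')+\tfrac{15}2|qq'|^2,\\
 &E_1(q)\cdot q'=2\sqrt3\,\re(q^3)\im(\bar qq'), \qquad E_0(q)=2(\re q^3)^2+\tfrac32|q|^6.
\end{align*}
Since $\frac5{\sqrt3}|qq'q''|\le\frac5{12}|q''|^2+5|qq'|^2$ and $|E_1(q)\cdot q'|\le2(\re q^3)^2+\frac32|qq'|^2$, we have
\begin{align}\label{coercive}
 E_2\ge\tfrac1{12}|q''|^2, \qquad E\ge\tfrac1{12}|q''|^2+\tfrac32|q|^6.
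\end{align}

Consider the integrable function
$$\tilde E=E-E_0(q_*)-\nabla E_0(q_*)\cdot r-E_1(q_*)\cdot q'.$$
Using the first inequality in \eqref{coercive} and Taylor's formula where $|r|\le1$, and the second inequality where $|r|>1$, we get
\begin{align}\label{Elower}
 \tilde E\ge c\big(|q''|^2+|r|^6\big)-C|r|\big(|r|+|q'|\big).
\end{align}
Both $E$ and $q$ obey local conservation laws whose fluxes tend at $\pm\infty$ to constants determined by $q_*$. The coefficients $\nabla E_0(q_*)$ and $E_1(q_*)$ have compactly supported derivatives. Moving all $x$-derivatives onto these coefficients, we obtain $|\frac d{dt}\int\tilde E\,dx|\le C(1+\|r\|_{L^2}^2)$. Integration by parts also gives
\begin{align}\label{interp}
 \|r'\|_{L^2}^2\le\|r\|_{L^2}\|r''\|_{L^2}, \qquad \|r'\|_{L^3}^2\le2\|r\|_{L^6}\|r''\|_{L^2}.
\end{align}
By \eqref{interp} and admissibility, $\int\tilde E\,dx\le C$ at $t=0$. It now follows from \eqref{Elower} and \eqref{interp} that $\|r''\|_{L^2}+\|r\|_{L^6}+\|r'\|_{L^2}+\|r'\|_{L^3}\le C_\tau$. For fixed $\e$, this bounds $r$ in $H^2$, so the solution is global. The estimate \eqref{bounds} follows from \eqref{miura} and $\|r\|_{L^\infty}^2\le C\|r\|_{L^2}\|r\|_{H^1}$.
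\end{proof}

\subsection{The eigenfunctions $\Psi^{(1)}$ and $\Psi^{(3)}$}
We fix the time and study \eqref{xpart} for a bounded continuous $a$. A quantity is called {\it tame} if its norm is at most $C(\lambda)(2+\|a\|_{L^\infty})^n$, where $n$ is an absolute constant and $C(\lambda)$ depends only on $\lambda$ and is locally bounded on the relevant domain. By \eqref{bounds}, a tame quantity grows at most like a power of $1/\e$.

If no component of a solution vanishes, then the ratios $m_j=\psi_{j+1}/\psi_j$ are $3$-periodic in $j$ and satisfy
\begin{align}\label{riccati}
 \e\,\partial_xm_j=m_jd_j, \qquad d_j:=a_{j+1}-a_j+m_{j+1}-m_j, \qquad m_1m_2m_3=\lambda.
\end{align}
Suppose that $\lambda=k^3$ with $k>0$ and that the $m_j$ are positive. Put $\mu_j=m_j-k$, $\sigma=\sum_{1}^3\mu_j\ge0$, and $Q=\sum_1^3(m_{j+1}-m_j)^2$. Then
\begin{align}\label{comparable}
 Q\asymp|\mu|^2\asymp\sigma(k+\sigma)
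\end{align}
with absolute constants. Indeed, for $k=1$ these three functions on the surface $m_1m_2m_3=1$ vanish only at $(1,1,1)$, have nondegenerate minima there, and are comparable to $\max m_j^2$ at infinity. By \eqref{riccati} and \eqref{comparable},
\begin{align}\label{sigmaineq}
 \e\sigma_x=\sum_{j=1}^3a_j(m_{j-1}-m_j)-\frac Q2\le|a|^2-c\,\sigma(k+\sigma).
\end{align}

For $\lambda\in\C_+$, the role of the positive vectors is played by the open cone
$$K_\lambda=\big\{\Psi\in\C^3 : w_j:=\im(\bar\psi_j\psi_{j+1})>0 \text{ and } z_j:=\im(\bar\psi_j\psi_{j+2})>0 \text{ for all } j\big\}.$$
Along a solution of \eqref{xpart},
$$\e\,\partial_xw_j=(a_j+a_{j+1})w_j+z_j, \qquad \e\,\partial_xz_j=(a_j+a_{j+2})z_j+w_{j+1}+|\psi_j|^2\im\lambda,$$
and $w_4=|\lambda|^2w_1$. The off-diagonal coefficients and the forcing term are nonnegative. Hence {\it a solution that lies in $K_\lambda$ at one point lies in $K_\lambda$ to the right of that point}. For $\Psi\in K_\lambda$, the numbers $\arg m_j$ and $\arg m_j+\arg m_{j+1}$ belong to $(0,\pi)$. The sum of the three arguments is then less than $3\pi/2$, and so
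\begin{align}\label{args}
 \arg m_j\ge0, \qquad \arg m_1+\arg m_2+\arg m_3=\arg\lambda.
\end{align}

Let $k_1=\lambda^{1/3}$ on $\Omega_1$ and $k_3=-(-\lambda)^{1/3}$ on $\Omega_3$, with principal branches, and let $k_2=-k_1-k_3$. For $\lambda\notin\R$, these are the three cube roots of $\lambda$.

\begin{proposition}[Basic properties of $\Psi^{(1)}$ and $\Psi^{(3)}$]\label{Psiprop}
Let $\Psi_X$ be the solution of \eqref{xpart} that is proportional to $(1,k_1,k_1^2)^T$ at $x=X<0$ and has $\psi_1(0)=1$. As $X\to-\infty$, it converges to a solution $\Psi^{(1)}$, analytic in $\lambda\in\Omega_1$, with the following properties:
\begin{enumerate}[$(a)$]
\item No component vanishes, and the ratios $m_j$ and $1/m_j$ are tame on $\Omega_1$.
\item The components are positive if $\lambda>0$, and \eqref{args} holds if $\lambda\in\C_+$.
\item If $\lambda>0$, then $\Psi^{(1)}$ is minimal at $-\infty$. Up to a factor, it is the only positive solution whose ratios are bounded and bounded away from zero.
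\end{enumerate}
The reflection \eqref{reflection} gives a corresponding solution $\Psi^{(3)}$ for $\lambda\in\Omega_3$. It is obtained from $(1,k_3,k_3^2)^T$ as $X\to+\infty$, has $\psi_1(0)=1$, and is minimal at $+\infty$ if $\lambda<0$.
\end{proposition}
\begin{proof}
The vector $(1,k_1,k_1^2)^T$ is positive for $\lambda>0$ and lies in $K_\lambda$ for $\lambda\in\C_+$. Both properties persist for $x\ge X$, and the lower half-plane is handled by conjugation. Thus $\Psi_X$ is well-defined, and for $x\ge X$ the functions $\log m_j$ are analytic in $\Omega_1$ with imaginary parts bounded by $\pi$. This implies $|\log m_j(x,\lambda)-\log m_j(x,1)|\le C(\lambda)$. At $\lambda=1$ we have $\sigma(X)=0$, so \eqref{sigmaineq} gives $\sigma\le C\|a\|_{L^\infty}$ for $x\ge X$. Since $m_1m_2m_3=1$ there, it follows that $m_j^{\pm1}$ are tame, uniformly in $X$. By Montel's theorem, $\Psi_X$ converges along a subsequence, and every limit satisfies $(a)$ and $(b)$.

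Let $\lambda>0$, let $\Psi$ be a positive solution with $\delta\le m_j\le1/\delta$ for some $\delta>0$, and let $Y$ be a real solution. The quotients $f_j=Y_j/\psi_j$ are $3$-periodic and obey $\e\,\partial_xf_j=m_j(f_{j+1}-f_j)$. The largest of them cannot increase and the smallest cannot decrease. Moreover, one of these two immediately follows the other in the cyclic order. Hence $\osc f:=\max f_j-\min f_j$ satisfies $\e\,\partial_x\osc f\le-\delta\osc f$ a.e. Unless $Y$ is a multiple of $\Psi$, it follows that $|Y|/|\Psi|\to\infty$ as $x\to-\infty$. This proves $(c)$, since a minimal solution is unique up to a factor. By the identity theorem, all subsequential limits of $\Psi_X$ coincide.
\end{proof}

\subsection{The projections $\Pi_j$}
The adjoint of \eqref{xpart} is the system $\e\,\partial_x\phi_j=-a_j\phi_j-\phi_{j-1}$, $\phi_{j-3}=\lambda\phi_j$, for a row vector $\Phi=(\phi_1,\phi_2,\phi_3)$. The product $\Phi\Psi$ is independent of $x$. The sequence $\phi_{-j}(-x)$ solves \eqref{xpart} with coefficients $a_{-j}(-x)$. Proposition \ref{Psiprop} therefore provides adjoint solutions $\Phi^{(j)}$ for $\lambda\in\Omega_j$, $j=1,3$. They are limits of solutions proportional to $(1,k_j^{-1},k_j^{-2})$ at $x=X$, where $X\to+\infty$ for $j=1$ and $X\to-\infty$ for $j=3$. Define
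$$\Pi_j=\frac{\Psi^{(j)}\Phi^{(j)}}{\Phi^{(j)}\Psi^{(j)}} \quad (j=1,3), \qquad \Pi_2=I-\Pi_1-\Pi_3.$$
From now on, $a$ comes from the solution in Proposition \ref{energyprop}, and $\Pi_j(P)$ is constructed at each time.

\begin{proposition}[Properties of $\Pi_j$]\label{Piprop}\leavevmode
\begin{enumerate}[$(a)$]
\item For $j=1,3$, the projection $\Pi_j$ is analytic and tame on $\Omega_j$.
\item For $\lambda\notin\R$, the $\Pi_j$ are projections of rank one with $\Pi_i\Pi_j=0$ for $i\ne j$.
\item $T(P,P')\Pi_j(P')=\Pi_j(P)T(P,P')$ for all $P,P'\in\R^2$ and $j=1,2,3$.
\item Let $\lambda\notin\R$, $P=(x,t)$, and $P'=(x',t)$. Then $\|T(P,P')\|\,|\Psi^{(j)}(x')|/|\Psi^{(j)}(x)|$ is tame for $j=1$ if $x\ge x'$, and for $j=3$ if $x\le x'$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\theta=\arg\lambda\in[0,\pi)$, let $\Phi=\Phi^{(1)}$, and let $Y$ be any vector whose ratios satisfy \eqref{args}. The ratios $\phi_j/\phi_{j+1}$ satisfy \eqref{args} as well. Hence the numbers $\phi_jY_j$ have arguments that are $3$-periodic in $j$ and change by at most $\theta$ from one index to the next. Any two indices are neighbors modulo $3$, so the three numbers lie in a sector of opening $\theta$. Consequently,
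\begin{align}\label{nocancel}
 |\Phi||Y|\ge|\Phi Y|\ge\cos(\theta/2)\sum_{j=1}^3|\phi_jY_j|\ge|\Phi||Y|/B,
\end{align}
where $B$ is tame. The choice $Y=\Psi^{(1)}$ proves $(a)$ for $j=1$. If $Y$ is a solution with $Y(x')\in K_\lambda$, then \eqref{nocancel} holds for all $x\ge x'$. Since $\Phi Y$ and $\Phi\Psi^{(1)}$ are constant,
$$\frac{|Y(x)|}{|Y(x')|}\le B\frac{|\Phi(x')|}{|\Phi(x)|}\le B^2\frac{|\Psi^{(1)}(x)|}{|\Psi^{(1)}(x')|}.$$
The open set $K_\lambda$ contains a basis that depends only on $\lambda$, so $(d)$ follows for $j=1$. The remaining cases of $(a)$ and $(d)$ follow by conjugation and reflection.

For $\lambda\notin\R$, we have $1+k_3/k_1+(k_3/k_1)^2=0$. The approximations of $\Phi^{(1)}$ and $\Psi^{(3)}$ that start at the same point $X$ thus have product zero. Letting $X\to+\infty$ gives $\Phi^{(1)}\Psi^{(3)}=0$. In the same way $\Phi^{(3)}\Psi^{(1)}=0$, and $(b)$ follows.

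For fixed $\e,t,\lambda$, the matrix $T((x,t),(x,0))$ and its inverse are bounded in $x$, because the coefficients of \eqref{tpart} are bounded. Time evolution therefore maps minimal solutions of \eqref{xpart} to minimal solutions, and likewise for the adjoint system. This proves $(c)$ for $j=1,3$ and $\lambda\in\Omega_j\cap\R$. The general case follows by analytic continuation.
\end{proof}

\subsection{Asymptotics of $\Psi^{(1)}$ as $k\to\infty$}

\begin{proposition}[Asymptotics of $\Psi^{(1)}$]\label{largekprop}
Let $\lambda=k^3$ with $k\ge1$, and put $w=\e\,\partial_x\log\psi_1^{(1)}-k$. Then $\|w\|_{3,ul}\le C_\tau/k$ for $|t|\le\tau$.
\end{proposition}
\begin{proof}
If $f\ge0$ is bounded and Lipschitz and $\e f_x\le f_0-\kappa f$ with $\kappa>0$, then Duhamel's formula and Minkowski's inequality give $\|f\|_{3,ul}\le\|f_0\|_{3,ul}/\kappa$. Applied to \eqref{sigmaineq}, this yields $\|\sigma\|_{3,ul}\le C_\tau/k$. Inequality \eqref{sigmaineq} also implies $\e(\sigma^5)_x\le C|a|^6-c\sigma^6$. Multiplying by $e^{-|x-y|}$ and integrating, we get $\|\sigma\|_{6,ul}\le C_\tau$. Hence $\|\mu\|_{6,ul}\le C_\tau$ by \eqref{comparable}. Next, \eqref{riccati} gives
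$$\e\,\partial_xd_j=k(d_{j+1}-d_j)+O\big(|\e a_x|+|a|^2+|\mu|^2\big).$$
Since $\sum d_j=0$, we have $\sum d_j(d_{j+1}-d_j)=-\frac32|d|^2$. The first observation, with $f=|d|$, now gives $\|d\|_{3,ul}\le C_\tau/k$. The three numbers $a_j+\mu_j$ have sum $\sigma$ and differences $d_j$, and the first of them is $w$. Thus $|w|\le\sigma+|d|$.
\end{proof}

\subsection{Proof of Theorem \ref{directth}}\label{directsubsec}
Existence and the bounds in $(i)$ follow from Proposition \ref{energyprop}. If $(U,V)$ is the difference of two solutions, then Gronwall's inequality for $\int(U^2+\frac{\e^2}3U_x^2+V^2)dx$ shows that it vanishes.

Before proving $(ii)$, we justify \eqref{cubic}. Two roots $z,z'$ of the cubic satisfy $z^2+zz'+z'^2=-2u_0\ge0$. If they have the same real part, this forces $z'=\bar z$, and then $\lambda$ is real. Next, the cubic equation can be written as $\prod_j(z-\alpha_j)=\lambda$ with $\alpha_j=2\re(\omega^{j+1}q_0)$. For $\lambda>0$, it has exactly one root in $(\max\alpha_j,\infty)$. This root is simple, and the other two have smaller real parts. Hence $p_1$ is analytic in $\Omega_1$, and by reflection $p_3$ is analytic in $\Omega_3$.

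For a slowly varying family, $a^\e\to\alpha$ in $L^1_{loc}$ at $t=0$. Hence $a^\e(x+\e s)\to\alpha(x)$ in $L^1_{loc}(dx\,ds)$. Every sequence $\e\to0$ thus has a subsequence along which $a^\e(x+\e\,\cdot)\to\alpha(x)$ in $L^1_{loc}$ for a.e.\ $x$. Fix such an $x$ and let $\lambda>0$. The functions $m_j^\e(x+\e\,\cdot)$ are uniformly Lipschitz, bounded, and bounded away from zero. Each limit solves \eqref{riccati} with $\e=1$ and the constant coefficients $\alpha(x)$. By Proposition \ref{Psiprop}$(c)$, it is the constant solution $m_j=p_1-\alpha_j$. Therefore $\e\,\partial_x\log\psi^\e=a_1^\e+m_1^\e\to p_1$ boundedly and a.e. This proves \eqref{g0p} for $g_1^0$, and $g_3^0$ is obtained by reflection.

To prove $(iii)$, suppose first that Assumption \ref{sepassumption} holds. The critical values of $z^3+2u_0z+v_0$ are $\lambda_\pm$. Its roots $\alpha_1>\alpha_2>\alpha_3$ are therefore real, smooth, and uniformly separated. With $a_3=-a_1-a_2$, the factorization \eqref{factor} holds provided that
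\begin{align}\label{a1eq}
 &\e^2a_{1xx}+3\e a_1a_{1x}+a_1^3+2u_0a_1+\e u_{0x}+v_0=0,\\ \label{a2eq}
 &\e a_{2x}+a_2^2+a_1a_2+a_1^2+2\e a_{1x}+2u_0=0.
\end{align}
Indeed, \eqref{a2eq} says that the two sides of \eqref{factor} differ by an operator of order zero, and \eqref{a1eq} says that this operator annihilates $\exp(\e^{-1}\int a_1)$. Let $Y_n$ be the Banach algebra with norm $\sum_{i\le n}\|(\e\partial_x)^if\|_{L^2\cap L^\infty}$. For $i<j$, the operator $\e\partial_x+\alpha_i-\alpha_j$ has an inverse $Y_n\to Y_{n+1}$ that is bounded uniformly in $\e$. With $a_1=\alpha_1+f$, equation \eqref{a1eq} becomes
$$(\e\partial_x+\alpha_1-\alpha_2)(\e\partial_x+\alpha_1-\alpha_3)f=\e f_0+\e f_1f-3\e ff_x-3\alpha_1f^2-f^3,$$
where $f_0$ and $f_1$ are bounded in every $Y_n$. For small $\e$, the contraction principle gives a solution $f=O(\e)$ in $Y_3$. The linearization of \eqref{a2eq} at $\alpha_2$ is $\e\partial_x+\alpha_2-\alpha_3+O(\e)$, so in the same way $a_2-\alpha_2=O(\e)$ in $Y_3$. Differentiating the equations shows that $a-\alpha\in H^\infty$. The resulting family is slowly varying with profile $(u_0,v_0)$.

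Suppose finally that $v_0=0$ and $0\le f:=-u_0/2\in\mathcal{S}(\R)$. The solution of $\e^2\phi_{xx}=f\phi$ with $\phi(-\infty)=1$ is positive and nondecreasing. The function $w=\e\phi_x/\phi$ tends to $0$ at $\pm\infty$ and solves $\e w_x=f-w^2$. Hence $0\le w\le\sup\sqrt f$ and $\int w^2=\int f$. The equation then shows that $w\in H^\infty$ and that $\e^2w_{xx}$ is bounded in $L^2$. Each limit of $w(x+\e\,\cdot)$ is a bounded nonnegative solution on $\R$ of $dw/ds=f(x)-w^2$, and thus equals $\sqrt{f(x)}$. So $q_0^\e=2iw/\sqrt3$ has the required properties. \qed

\section{The function $g$}\label{gsec}
Consider an admissible family. For $j=1,3$, extend $\Psi^{(j)}$ from $t=0$ to a solution of \eqref{xpart}--\eqref{tpart}. By Proposition \ref{Piprop}$(c)$, at each time it is a nonzero multiple of the solution in Proposition \ref{Psiprop}. We can therefore define
$$g_j^\e(P,\lambda)=\e\log\psi_1^{(j)}(P,\lambda), \qquad P\in\R^2,\ \lambda\in\Omega_j,$$
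using the continuous branch that vanishes at $P=0$. This function is analytic in $\lambda$ and real for real $\lambda$.

\begin{proposition}[Basic properties of $g$]\label{gprop}
Every sequence $\e\to0$ has a subsequence along which $g_j^\e\to g_j$ locally uniformly on $\R^2\times\Omega_j$ for $j=1,3$. Put $g_2=-g_1-g_3$ and $G=\re g$.
\begin{enumerate}[$(a)$]
\item For $P,P'$ in the strip $|t|\le\tau$,
\begin{align}\label{holder}
 |G(P,\lambda)-G(P',\lambda)|\le C_\tau(1+|\lambda|)^{2/3}\big(|P-P'|^{1/3}+|P-P'|\big).
\end{align}
\item There is an $M\in L^3_{loc}(\R^2)$ such that $|\nabla_PG(\cdot,\lambda)|\le(1+|\lambda|)^{2/3}M$ for all $\lambda$.
\item For $\lambda\notin\R$ and $j=1,2,3$,
$$\e\log\|T(P,P')\Pi_j(P')\|\to G_j(P,\lambda)-G_j(P',\lambda).$$
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\nu=(1+|\lambda|)^{1/3}$ and $|\Psi|_\lambda^2=\sum_1^3\nu^{-2j}|\psi_j|^2$. Every nonzero solution of \eqref{xpart}--\eqref{tpart} satisfies
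\begin{align}\label{gradient}
 \big|\nabla_P\,\e\log|\Psi|_\lambda\big|\le\nu^2M^\e, \qquad M^\e=C(1+|a|^2+|\e a_x|).
\end{align}
By \eqref{bounds}, the functions $M^\e$ are uniformly bounded in $L^3$ on the unit squares of any strip. Morrey's inequality shows that $\e\log|\Psi|_\lambda$ obeys the estimate \eqref{holder}. In particular,
\begin{align}\label{Tbound}
 \e\log\|T(P,P')^{\pm1}\| \ \text{ is bounded above, locally uniformly in } \lambda\in\C.
\end{align}
Since $m_j^{\pm1}$ are tame, $\re g_j^\e=\e\log|\Psi^{(j)}|_\lambda+o(1)$ locally uniformly on $\R^2\times\Omega_j$. The theorems of Montel and Arzel\`a-Ascoli now give a convergent subsequence and $(a)$. Passing to a weak limit of $M^\e$ in \eqref{gradient} gives $(b)$.

For $\lambda\notin\R$, let $\Psi^{(2)}$ be a nonzero solution in the range of $\Pi_2$. Then
$$\|T(P,P')\Pi_j(P')\|=\|\Pi_j(P')\|\frac{|\Psi^{(j)}(P)|}{|\Psi^{(j)}(P')|},\qquad j=1,2,3,$$
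where $\|\Pi_j\|\ge1$ is tame. This proves $(c)$ for $j=1,3$. Hadamard's inequality, applied to the matrix with columns $\Psi^{(j)}$ and to its inverse, gives
$$1\le\frac{|\Psi^{(1)}||\Psi^{(2)}||\Psi^{(3)}|}{|\det(\Psi^{(1)},\Psi^{(2)},\Psi^{(3)})|}\le\|\Pi_1\|\|\Pi_2\|\|\Pi_3\|.$$
The determinant is independent of $P$, so $(c)$ holds also for $j=2$.
\end{proof}

For the rest of this section, $g$ is a limit as in Proposition \ref{gprop}. The next lemma is the key step.

\begin{lemma}[Jump condition for $g$]\label{jumplemma}
For all $P,P'\in\R^2$ and $j=1,3$, the function $|h_j(P,\cdot)-h_j(P',\cdot)|$ is subharmonic in $\Omega_j$.
\end{lemma}
\begin{proof}
We take $j=3$; the other case is symmetric. Let $D=G(P,\cdot)-G(P',\cdot)$. The matrix $S=T(P,P')(I-\Pi_3(P'))$ is analytic in $\Omega_3$, so $\e\log\|S\|$ is subharmonic there. By \eqref{Tbound} and Proposition \ref{Piprop}$(a)$, these functions are locally uniformly bounded above and below. For $\lambda\notin\R$, we have $S=T\Pi_1+T\Pi_2$ and $T\Pi_i=S\Pi_i$ for $i=1,2$. Since the projections are tame, Proposition \ref{gprop}$(c)$ yields
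$$\e\log\|S\|\to\max(D_1,D_2)=\tfrac12|D_1-D_2|-\tfrac12D_3.$$
By dominated convergence, the limit is subharmonic in $\Omega_3$. As $D_3$ is harmonic in $\Omega_3$, the lemma follows.
\end{proof}

\begin{lemma}[Monotonicity in $x$]\label{monolemma}
For $x\ne x'$, the quotient $\Gamma=(G(x,t,\cdot)-G(x',t,\cdot))/(x-x')$ satisfies $\Gamma_1\ge\Gamma_2\ge\Gamma_3$ in $\C\setminus\R$. Both inequalities are strict for any limit of such quotients that obey a common bound $C(1+|\lambda|)^{2/3}$. In particular, for $\lambda\notin\R$ and $j=1,3$, the function $h_j(y,0,\lambda)$ is nondecreasing in $y$ and tends to $\pm\infty$ as $y\to\pm\infty$.
\end{lemma}
\begin{proof}
The inequalities follow from Propositions \ref{Piprop}$(d)$ and \ref{gprop}$(c)$. For $\lambda=k^3>0$, the solution $\Psi^{(1)}$ obeys $\e\,\partial_x\log(\psi_1\psi_2\psi_3)=3k+\sigma\ge3k$. Hence $\Gamma_1(k^3)\ge k$.

These properties pass to a limit $\Gamma$, and $\Gamma_j$ is harmonic in $\Omega_j$ for $j=1,3$. Suppose that $\Gamma_1=\Gamma_2$ or $\Gamma_2=\Gamma_3$ at a nonreal point. By the maximum principle and conjugation symmetry, the equality holds throughout $\C\setminus\R$. Then $\Gamma_1$ is a constant multiple of $\Gamma_3$, so it is harmonic in $\C\setminus\{0\}$. It is bounded near $0$ and grows sublinearly, so it is constant. This contradicts $\Gamma_1(k^3)\ge k$. The last assertion follows by considering limits of $G(y,0,\cdot)/y$, which form a normal family for $|y|\ge1$ by \eqref{holder}.
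\end{proof}

\begin{lemma}[Asymptotics of $g$ as $k\to\infty$]\label{ginftylemma}
Suppose that $(u^\e,v^\e)$ converges weakly to $(\bar u,\bar v)$ in $L^2_{loc}(\R^2)$ along the subsequence that defines $g$. Then $g$ has property {\upshape(c)} of RH problem \ref{RHg}, and \eqref{recover} holds.
\end{lemma}
\begin{proof}
The growth bound follows from \eqref{holder}. Let $k\ge1$, $f_k^\e=k(g_1^\e(x,t,k^3)-kx-k^2t)$, and $f_k=\lim_{\e\to0}f_k^\e$. With $w$ as in Proposition \ref{largekprop}, the equations $\e\psi_t=\mathsf{A}\psi$ and $\mathsf{L}\psi=k^3\psi$ give
\begin{align*}
 &\partial_xf_k^\e=kw, \qquad \partial_tf_k^\e=k\big(\e w_x+2kw+w^2+\tfrac43u\big),\\
 &k(3kw+2u)+v+3kw^2+w^3+2uw=-\e\,\partial_x\big(\e w_x+\tfrac32(k+w)^2+u\big).
\end{align*}
For fixed $k$, the terms with an explicit factor $\e$ tend to zero as distributions. Up to such terms,
$$\partial_xf_k^\e=-\tfrac23u-\tfrac1{3k}(v+3kw^2+w^3+2uw), \qquad \partial_tf_k^\e=-\tfrac23v-\big(kw^2+\tfrac23w^3+\tfrac43uw\big).$$
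By \eqref{bounds} and Proposition \ref{largekprop}, the last term in each formula is $O(1/k)$ in the norm $\|\cdot\|_{1,ul}$, uniformly in $\e$ and $|t|\le\tau$. Thus $\nabla_Pf_k\to-\frac23(\bar u,\bar v)$ as distributions when $k\to\infty$.

We also have $\|\partial_xf_k\|_{3,ul}\le C_\tau$. Mollifying $f_k$ in $x$ on a scale $\delta\le1$ therefore changes it by $O(\delta^{2/3})$, and the mollified function has time derivative $O(1/\delta)$. Hence the $f_k$ are equicontinuous on strips. Since they vanish at the origin, they converge locally uniformly to a function $g^{(1)}$ with gradient $-\frac23(\bar u,\bar v)$. The asymptotics of $g_3$ follow by reflection.
\end{proof}

\section{Proof of Theorems \ref{RHth} and \ref{kineticth}}\label{RHsec}

\subsection{Proof of Theorem \ref{RHth}}
Every sequence $\e\to0$ has a subsequence along which $g^\e\to g$ and $(u^\e,v^\e)$ converges weakly in $L^2_{loc}(\R^2)$. Assumption \ref{convassumption} and the identity theorem give $g(y,0,\cdot)=g^0(y,\cdot)$. By Lemma \ref{jumplemma} with $P'=(y,0)$ and by Lemma \ref{ginftylemma}, the triple $g(x,t,\cdot)$ solves RH problem \ref{RHg}, and the weak limit is given by \eqref{recover}. According to Proposition \ref{uniqueprop}, the solution of the RH problem is unique. The limits are therefore independent of the subsequence, and the whole family converges. Finally, \eqref{system} and \eqref{bounds} show that $t\mapsto(u^\e,v^\e)$ is locally bounded in $L^2_{loc}(\R)$ and locally Lipschitz in $H^{-3}_{loc}(\R)$, uniformly in $\e$. Hence the convergence holds for each $t$, and the limit is weakly continuous. \qed

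\subsection{Proof of Theorem \ref{kineticth}}
A continuous function in $W^{1,3}_{loc}(\R^2)$ is differentiable a.e.\ \cite[Section 6.2]{EG1992}. By Proposition \ref{gprop}$(b)$, a.e.\ point $P$ is therefore a Lebesgue point of $M^3$ at which $g_i(\cdot,\lambda)$ is differentiable for $i=1,3$ and all rational $\lambda\in\Omega_i\cap\R$. Fix such a point. By Morrey's inequality, the difference quotients of $G$ at $P$ with small increments are bounded by $C(1+|\lambda|)^{2/3}$. By Vitali's theorem, the difference quotients of $g_i$ in any direction converge locally uniformly on $\Omega_i$, and the limit is linear in the direction. Thus $\gamma$ and $\beta$ exist. Lemma \ref{monolemma} shows that $\gamma>0$ in $\C\setminus\R$, and Lemma \ref{jumplemma} shows that $|f|$ is subharmonic in $\Omega_j$ for every real linear combination $f=s\gamma+s'\beta$.

By Lemma \ref{partslemma}, $f$ belongs to $H^1_{loc}(\Omega_j)$ and is a difference of two locally bounded subharmonic functions. Hence $\Delta f$ is a Radon measure, and the averages of $f$ over small disks converge at every point. In particular, $\rho\ge0$ and $\iota$ are Radon measures. The equation $\rho_t+\iota_x=0$ expresses the equality of mixed derivatives of $h_j$.

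Radial mollifications of $f$ converge to $f$ in $H^1_{loc}$, and also pointwise with locally uniform bounds. For $0\le\zeta\in C_c^\infty(\Omega_j)$, it follows that
$$\int\zeta f\,d(\Delta f)=-\int\nabla f\cdot\nabla(\zeta f)=-\int\nabla|f|\cdot\nabla(\zeta|f|)\ge0.$$
Let $\hat\rho$ and $\hat\iota$ be the densities of $\rho$ and $\iota$ with respect to $\rho+|\iota|$. We have shown that, a.e.\ with respect to this measure,
$$(s\gamma+s'\beta)(s\hat\rho-s'\hat\iota)\ge0 \quad \text{for all rational } s,s'.$$
A product of two linearly independent linear forms takes negative values. The two forms are therefore dependent, which means that $\gamma\hat\iota+\beta\hat\rho=0$.

As $s\to+\infty$, the subharmonic functions $(\pm\beta-s\gamma)^+$ decrease to zero in $\C\setminus\R$. By the mean value inequality, they do so uniformly on compact subsets of $\Omega_j$. Taking averages over small disks, we get $|\beta|\le s\gamma+o(1)$ at each point of $\Omega_j$. Hence $\beta=0$ wherever $\gamma=0$. \qed

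\section{Proof of Theorem \ref{LLth}}\label{LLsec}
By Theorem \ref{directth}, we may apply Theorem \ref{RHth} with $g^0$ given by \eqref{g0p}. We will construct the solution of RH problem \ref{RHg} from the minimizer of $J_{x,t}$.

Let $G^0=\re g^0$ and $n(y,\lambda)=\int_0^y\rho_0(y',\lambda)dy'$, and let $Z_{x,t}$ be the vector with components $\re(k_jx+k_j^2t)$. Then $[G^0(y,\cdot)]=H(y,\cdot)$ and $[Z_{x,t}]=0$.

\begin{lemma}[Green's formulas]
If $V\in\mathcal{V}$ is bounded and has bounded support, then
\begin{align}\label{green}
 \frac1\pi\int_{\C_+}\nabla G^0(y,\cdot)\cdot\nabla V=-\int_\R n(y,\lambda)[V]\,d\lambda, \qquad
 \frac1\pi\int_{\C_+}\nabla Z_{x,t}\cdot\nabla V=-\ell_{x,t}(V).
\end{align}
\end{lemma}
\begin{proof}
Fix $y'$. Each $p_j(y',\cdot)$ is injective, so its Dirichlet integral over a half-disk equals the area of the image. This is bounded uniformly in $y'$. On $\R$, the derivative of $\re p_j$ with respect to $\im\lambda$ is
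$$-\im\frac1{3p_j^2+2u_0}=\frac{6\re p_j\im p_j}{|3p_j^2+2u_0|^2}.$$
We have $\lambda_-\le0\le\lambda_+$, and all roots are real between these points. For $\lambda<\lambda_-$, the root $p_3$ is real and $p_1=\bar p_2$ lies in the first quadrant. For $\lambda>\lambda_+$, the root $p_1$ is real and $p_3=\bar p_2$ lies in the second quadrant. The derivative of $\re p$ is therefore $\pi\rho_0\,(1,-1,0)$ for $\lambda<0$ and $\pi\rho_0\,(0,1,-1)$ for $\lambda>0$. The integral of $\pi\rho_0$ over an interval on either half-line is an increment of $|\im p_2|$, so it is bounded uniformly in $y'$. Green's formula, followed by integration in $y'$, gives the first identity.

For $Z_{x,t}$, the same computation applies with $\pi\rho_0$ replaced by $(x-2kt)/(2\sqrt3\,k^2)$, where $k$ is the real cube root of $\lambda$. Since $d\lambda=3k^2dk$, this gives the second identity.
\end{proof}

The proof shows that $\rho_0(\cdot,\lambda)$ is locally integrable for a.e.\ $\lambda$. For such $\lambda$, the function $N(\cdot,\lambda)$ is convex and lower semicontinuous. As $H$ is nondecreasing in $y$, the supremum in \eqref{Ndef} with $s=H(y,\lambda)$ is attained at $y$. Consequently, $N(0,\lambda)=0$ and
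\begin{align}\label{subgradient}
 N(s,\lambda)\ge N(H(y,\lambda),\lambda)+n(y,\lambda)\big(s-H(y,\lambda)\big), \qquad s,y\in\R.
\end{align}

Fix $R>\sup_y|\lambda_\pm(y)|$. For each real $\lambda$ with $|\lambda|>R$, we have $H=0$ and $\inf_y\rho_0>0$, so that $N(s,\lambda)=\infty$ unless $s=0$. We may thus minimize over the subspace $\mathcal{V}_R$ on which $[W]$ vanishes outside $[-R,R]$. By Poincar\'e's inequality, applied to $W_1-W_2$ and $W_2-W_3$, this is a Hilbert space with norm $\|\nabla W\|_{L^2}$. The trace theorem shows that $W\mapsto[W]$ is bounded into $L^4(-R,R)$. Since $|\lambda|^{-2/3}\in L^{4/3}(-R,R)$, the functional $\ell_{x,t}$ is bounded.

Hence $J_{x,t}$ is strongly convex, lower semicontinuous by Fatou's lemma, and finite at $0$. It has a unique minimizer $W$, which is a Lipschitz function of $(x,t)$. As a minimum of affine functions with a continuous minimizer, $F$ is concave and $C^1$, and
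\begin{align}\label{Fx}
 F_x=-\ell_{1,0}(W).
\end{align}
Extend $W$ by $W(\bar\lambda)=W(\lambda)$, and put $G=W+Z_{x,t}$.

\begin{lemma}[The minimizer solves the RH problem]
We have $G=\re g$, where $g$ solves RH problem \ref{RHg}. Moreover, $g^{(1)}=-F_x$.
\end{lemma}
\begin{proof}
Variations that do not change $[W]$ give
\begin{align}\label{freevar}
 \int_{\C_+}\nabla W\cdot\nabla V=0 \qquad \text{if } V\in\mathcal{V} \text{ and } [V]=0.
\end{align}
Taking $V=\zeta\,(2,-1,-1)$ with $\zeta\in C_c^\infty(\Omega_1)$, we see that $W_1$ is harmonic in $\Omega_1$. Similarly, $W_3$ is harmonic in $\Omega_3$. These domains are simply connected, so $G=\re g$ for a triple $g$ with property (a).

We prove (b) for $j=3$; for $j=1$, replace $(1,-1,0)$ by $(0,1,-1)$ below. Let $f=h_3-h_3^0(y,\cdot)$, whose trace on the negative half-line is $[W]-H(y,\cdot)$. For $0\le\zeta\in C_c^\infty(\Omega_3)$ and $\delta>0$, put
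$$\chi=\frac{f}{\sqrt{f^2+\delta^2}}, \qquad V=\tfrac12\zeta\chi\,(1,-1,0).$$
For small $s>0$, the number $[W]-s[V]$ is at each point a convex combination of $[W]$ and $H(y,\cdot)$. By convexity and \eqref{subgradient},
$$N([W]-s[V],\lambda)\le N([W],\lambda)-s\,n(y,\lambda)[V].$$
Insert this in $J_{x,t}(W-sV)\ge J_{x,t}(W)$, divide by $s$, and let $s\to0$. By \eqref{green}, the result is
$$0\ge\int_{\C_+}\nabla(G-G^0(y,\cdot))\cdot\nabla V=\frac12\int_{\C_+}\nabla f\cdot\nabla(\zeta\chi)\ge\frac12\int_{\C_+}\chi\nabla f\cdot\nabla\zeta.$$
As $\delta\to0$, we obtain $\int_{\C_+}\nabla|f|\cdot\nabla\zeta\le0$. The same holds in the lower half-plane, so $|f|$ is subharmonic in $\Omega_3$.

We turn to (c). Since $|G|^2=\frac12h_j^2+\frac32G_j^2$ for $j=1,3$, property (b) with $y=0$ shows that $|G|$ is subharmonic in $\C\setminus\{0\}$. It belongs to $H^1_{loc}(\C)$, and a point has zero capacity. Hence $|G|$ is subharmonic in $\C$, and in particular locally bounded.

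On $(-\infty,-R)$, the difference $W_1-W_2$ vanishes and the sum $W_1+W_2$ is harmonic. By the reflection principle, $W_1$ and $W_2$ continue into each other across this half-line, as do $k_1$ and $k_2$. The same is true of $W_2$ and $W_3$ across $(R,\infty)$. Thus $W_j(\lambda)=w(k_j(\lambda))$ for a single function $w(k)$, harmonic in $|k|>R^{1/3}$, with finite Dirichlet integral. Since $\sum W_j=0$ and $w(\bar k)=w(k)$,
\begin{align}\label{Wexp}
 W_j=c_1\re(k_j^{-1})+O(|\lambda|^{-2/3}), \qquad \lambda\to\infty,
\end{align}
with a real constant $c_1$, and the expansion may be differentiated. This proves (c) and shows that $g^{(1)}=c_1$.

Finally, let $Z=Z_{1,0}$, and let $\zeta$ be a radial cutoff function that equals $1$ for $|\lambda|\le R$. We use \eqref{green} with $V=\zeta W$ and \eqref{freevar} with $V=\zeta Z$. In view of \eqref{Fx}, their difference reads
$$F_x=\frac1\pi\int_{\C_+}\nabla\zeta\cdot\sum_{j=1}^3(W_j\nabla Z_j-Z_j\nabla W_j).$$
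By \eqref{Wexp} and the identity $\sum_j\cos^2(\arg k_j)=\frac32$, the radial component of the sum is $c_1/|\lambda|+O(|\lambda|^{-4/3})$. Dilating $\zeta$, we obtain $F_x=-c_1$.
\end{proof}

By uniqueness, $g$ is the solution that appears in Theorem \ref{RHth}. Substituting $g^{(1)}=-F_x$ in \eqref{recover} gives \eqref{LLformula}. \qed

\appendix
\section{Uniqueness for RH problem \ref{RHg}}

\begin{proposition}[Uniqueness of $g$]\label{uniqueprop}
Let $g^0$ come from an admissible family that satisfies Assumption \ref{convassumption}. Then RH problem \ref{RHg} has at most one solution for each $(x,t)$.
\end{proposition}

We need two lemmas. Let $\Omega$ be $\Omega_1$ or $\Omega_3$. Let $\mathcal{H}$ be the space of real functions that are harmonic in $\C\setminus\R$, invariant under $\lambda\mapsto\bar\lambda$, and bounded on bounded sets. We write $f^\pm=\max(\pm f,0)$. Recall that a locally bounded subharmonic function $f$ belongs to $H^1_{loc}$ and satisfies $\int\nabla f\cdot\nabla\zeta\le0$ for every compactly supported $0\le\zeta\in H^1$.

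\begin{lemma}\label{partslemma}
If $f\in\mathcal{H}$ and $|f|$ is subharmonic in $\Omega$, then $f\in H^1_{loc}(\Omega)$, and $f^+$ and $f^-$ are subharmonic in $\Omega$.
\end{lemma}
\begin{proof}
We have $|\nabla f|=|\nabla|f||$ a.e., so $f$ is of class $H^1$ up to the real line from each side, locally in $\Omega$. The two traces agree by symmetry, and thus $f\in H^1_{loc}(\Omega)$. Let $0\le\zeta\in C_c^\infty(\Omega)$ and $\chi=\min(f^\pm/\delta,1)$. Then
$$0\ge\int\nabla|f|\cdot\nabla(\zeta\chi)\ge\int\chi\nabla f^\pm\cdot\nabla\zeta.$$
Letting $\delta\to0$ completes the proof.
\end{proof}

\begin{lemma}[Comparison]\label{comparisonlemma}
Let $f,\tilde f\in\mathcal{H}$, and let $f_y\in\mathcal{H}$, $y\in\R$, be a family with $f_0=0$. Suppose that $y\mapsto f_y$ is nondecreasing, that it is continuous with respect to uniform convergence on bounded sets, and that $f_y\to\pm\infty$ pointwise in $\C\setminus\R$ as $y\to\pm\infty$. If $|f-f_y|$ and $|\tilde f-f_y|$ are subharmonic in $\Omega$ for all $y$, then so is $|f-\tilde f|$.
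\end{lemma}
\begin{proof}
By Lemma \ref{partslemma}, all the functions belong to $H^1_{loc}(\Omega)$. Put $w=f-\tilde f$. By symmetry, it suffices to show that $w^+$ is subharmonic. Fix $0\le\zeta\in C_c^\infty(\Omega)$ and $\delta>0$.

The subharmonic functions $(f-f_y)^+$ decrease to zero a.e.\ as $y\to+\infty$. By the mean value inequality, they do so uniformly on the support of $\zeta$. The same is true of $(f_y-\tilde f)^+$ as $y\to-\infty$. We can therefore choose $y_0<\dots<y_n$ so that, on this support,
$$\tilde f\ge f_{y_0}-\delta, \qquad f\le f_{y_n}+\delta, \qquad f_{y_{i+1}}-f_{y_i}\le\delta.$$
Let $\theta_i=\min\big((f-f_{y_i})^+,(f_{y_i}-\tilde f)^+\big)$. At a point of the support where $w\ge4\delta$, the number $(f+\tilde f)/2$ lies between $f_{y_0}$ and $f_{y_n}$, and hence within $\delta$ of some $f_{y_i}$. At such a point, $\sum_i\theta_i\ge\delta$. Define
$$\chi=\min\big((w-4\delta)^+/\delta,1\big), \qquad \zeta_i=\frac{\zeta\chi\theta_i}{\max(\sum_l\theta_l,\delta)}.$$
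The $\zeta_i$ are nonnegative $H^1$ functions with compact support, and $\sum_i\zeta_i=\zeta\chi$. Almost everywhere on $\{\theta_i=0\}$, we have $\nabla\zeta_i=0$. On $\{\theta_i>0\}$, the function $w$ coincides with the subharmonic function $|f-f_{y_i}|+|\tilde f-f_{y_i}|$, so their gradients agree a.e.\ there. Hence $\int\nabla w\cdot\nabla\zeta_i\le0$. Summing over $i$ and using $\nabla w\cdot\nabla\chi\ge0$, we find $\int\chi\nabla w\cdot\nabla\zeta\le0$. As $\delta\to0$, this becomes $\int\nabla w^+\cdot\nabla\zeta\le0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{uniqueprop}]
Let $g$ and $\tilde g$ be two solutions, and put $D=\re(g-\tilde g)$. By \eqref{holder} and Lemma \ref{monolemma}, the family $f_y=h_j^0(y,\cdot)$ satisfies the hypotheses of Lemma \ref{comparisonlemma}. Thus $|h_j-\tilde h_j|$ is subharmonic in $\Omega_j$, and so is
$$|D|^2=\tfrac12(h_j-\tilde h_j)^2+\tfrac32D_j^2, \qquad j=1,3.$$
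Since $\Omega_1\cup\Omega_3=\C\setminus\{0\}$ and $D$ is bounded near $0$, the function $|D|^2$ is subharmonic in $\C$.

Suppose that $D\not\equiv0$, and let $S(R)$ be the supremum of $|D|$ over $\{|\lambda|<R\}\setminus\R$. For large $R$, we have $c\le S(R)\le CR^{2/3}$. Hence there are $R_n\to\infty$ with $S(2R_n)\le2S(R_n)$. The functions $D^n(\lambda)=D(R_n\lambda)/S(R_n)$ are bounded by $2$ for $|\lambda|<2$, and the supremum of $|D^n|$ over the unit disk is $1$.

The component $D_1^n$ is harmonic in the slit disk $\Omega_1\cap\{|\lambda|<2\}$ and invariant under conjugation. By (c), it tends to zero on the interval $(0,2)$. Every locally uniform limit therefore vanishes on this interval together with its normal derivative, and so vanishes identically. The same argument applies to $D_3^n$ on $(-2,0)$. Thus $D^n\to0$ boundedly and a.e.\ in $|\lambda|<2$. The mean value inequality for $|D^n|^2$ then shows that $D^n\to0$ uniformly in the unit disk, which is a contradiction. Hence $D=0$, and the reality condition in (a) gives $g=\tilde g$.
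\end{proof}

\end{document}
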